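\documentclass[11pt, oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\vr}{vr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sfat}{sfat}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{rem}{Remark}

\title{Chasing Convex Bodies Nearly Optimally in Every Normed Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In convex body chasing, a player in a normed space $X$ must enter each of a sequence of convex sets, and competes with the shortest path that does so in hindsight. With unlimited general requests, the competitive ratio is $\Theta(d)$ in every $d$-dimensional space. When the requests are nested or limited in number, the ratio depends on the norm, and it has been known only for special spaces such as $\ell^p_d$.

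We determine it in every normed space, up to polylogarithmic factors. For $T$ requests, nested or not, the ratio is given within a factor $O(\log^5T)$ by the sequential fat-shattering dimension of the unit ball. In particular, general chasing is never harder than nested chasing by more than this factor. For arbitrarily many nested requests in dimension $d$, the ratio is given within a factor $O(\log^2 d)$ by the least Gaussian width of a linear image of the unit ball that contains the Euclidean ball. It follows that a hypercube, placed in a suitable quotient of $X$, is a nearly optimal nested adversary for every norm. It also follows that the mirror map bound of Bubeck, Klartag, Lee, Li and Sellke, which they conjectured to be nearly tight in all normed spaces, can be too large by a factor $d^{1/4}$.
\end{abstract}

\section{Introduction}

The \emph{convex body chasing} problem of Friedman and Linial \cite{FL} is played in a real normed space $X$. A player starts at $x_0=0$ and receives convex bodies $K_1,K_2,\dots,K_T$ one at a time. After seeing $K_t$ it chooses $x_t\in K_t$, and in total it pays
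\[\sum_{t=1}^T\|x_t-x_{t-1}\|.\]
An algorithm is $C$-competitive if it always pays at most $C\cdot\OPT$, where $\OPT$ is the least cost achievable with all requests known in advance. In the \emph{nested} problem \cite{BBEKU}, the requests satisfy $K_1\supseteq K_2\supseteq\cdots$.

The unrestricted problem is now understood. After the first finite bound \cite{BLLS}, ratio $O(d)$ was achieved in Euclidean space \cite{AGGT} and in all $d$-dimensional spaces \cite{Sel}. Christianson \cite{Chr} recently proved an $\Omega(d)$ lower bound for every norm. Such a lower bound needs exponentially long, non-nested sequences: in Euclidean space the ratio is $O(\sqrt{d\log T})$ for $T$ requests \cite{AGGT,Sel}, and $O(\sqrt{d\log d})$ for nested requests \cite{BKLLS}.

In these two regimes the norm matters, and the question is how. Bubeck, Klartag, Lee, Li and Sellke \cite{BKLLS} improved the $O(d\log d)$ nested bound of \cite{ABCGL} to
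\[O\big(\sqrt{d\,D(X)\log d}\big),\]
where $D(X)$ is the infimum of all $D$ such that some $1$-strongly convex function on $X$ takes values in $[0,D]$ on the unit ball. They showed that this is tight up to a factor $O(\log d)$ for $\ell^p_d$, and conjectured that it is nearly tight in general. For $T\le d$ nested requests, Mart\'inez-Rubio and Guzm\'an \cite{MG} found nearly matching bounds in $\ell^p$ geometries. In this paper we answer the question for all norms.

\subsection{Notation and a Reduction}

A convex body is a nonempty compact convex set, possibly with empty interior. We write $R_T(X)$ for the optimal competitive ratio on sequences of at most $T$ requests, $N_T(X)$ for the optimal ratio on at most $T$ nested requests, and $N(X)$ for the optimal ratio on nested sequences of any length. Algorithms are deterministic. Randomization does not help, because a randomized algorithm can be replaced by its mean position.

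The unit balls of $X$ and its dual are $B_X$ and $B_{X^*}$, and the dual norm is $\|\cdot\|_*$. In $\R^d$ we write $|\cdot|$ for the Euclidean norm, $B_2$ for its unit ball, and $g$ for a standard Gaussian vector. A convex body $K$ has support function $h_K(\theta)=\max_{x\in K}\langle\theta,x\rangle$ and \emph{Gaussian width} $w(K)=\E h_K(g)$. The symbol $\lesssim$ hides only universal constants. We assume throughout that $X\neq\{0\}$ and $d,T\geq2$.

As usual \cite{BBEKU,ABCGL}, a doubling argument lets us assume that $\OPT\le1$.

\begin{lem}\label{lem:reduction}
In any of the three problems above, suppose that some algorithm pays at most $M$ on every sequence with $\OPT\le1$. Then there is an $8M$-competitive algorithm.
\end{lem}

\begin{proof}
By scaling, for each $i\in\mathbb Z$ there is an algorithm $\mathcal A_i$ that pays at most $2^iM$ when $\OPT\le 2^i$. Stay at $0$ while the requests so far have $\OPT=0$. While they have $\OPT\in(2^{i-1},2^i]$, take the position that $\mathcal A_i$ would have after all of them. Even if we return to the origin after each such epoch, epoch $i$ costs at most $2^{i+1}M$. Now sum over $i$.
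\end{proof}

\subsection{Our Results}

The paper has two parts. The first concerns a finite number of requests and makes no reference to the dimension.

\begin{defn}
A \emph{tree of depth $n$} in a set $A\subseteq X$ is a family of points $z_\eps\in A$ indexed by $\eps\in\{\pm1\}^n$. For a string of signs $\alpha$, let $K_\alpha=\conv\{z_\eps:\eps\text{ begins with }\alpha\}$. The tree is \emph{$\delta$-shattered} if $\dist(K_{\alpha+},K_{\alpha-})\ge2\delta$ for every $\alpha$ of length less than $n$. Let $\sfat_\delta(A)$ be the supremum of the depths of $\delta$-shattered trees in $A$, with $\sfat_\delta(\emptyset)=-1$, and set
\[S_T(X)=\sup_{\delta>0}\ \delta\cdot\min\big(T,\sfat_\delta(B_X)\big).\]
\end{defn}

By the Hahn--Banach theorem, $\sfat$ is the sequential fat-shattering dimension \cite{RST} of $A$, viewed as a class of functions on $B_{X^*}$. The pair $\pm z$ with $\|z\|=1$ shows that $S_T(X)\ge1$.

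\begin{thm}\label{thm:horizon}
For every normed space $X$, of finite or infinite dimension, and every $T$,
\[S_T(X)\le N_T(X)\le R_T(X)\lesssim S_T(X)\log^5T.\]
\end{thm}

So with polynomially many requests, the nested problem contains essentially all of the difficulty of the general one. By \cite{Chr}, some factor growing with $T$ is needed in the last inequality.

The second part gives a geometric formula in dimension $d$, which is valid for arbitrarily many nested requests.

\begin{defn}
For $X=(\R^d,\|\cdot\|)$, let $W(X)=\min\{w(AB_X): A\text{ linear},\ AB_X\supseteq B_2\}$.
\end{defn}

\begin{thm}\label{thm:width}
For every $d$-dimensional normed space $X$ and every $T$,
\[\frac{W(X)}{\log^{3/2}d}\lesssim N_d(X)\le N(X)\lesssim W(X)\sqrt{\log d},\qquad\qquad R_T(X)\lesssim W(X)\sqrt{\log T}.\]
\end{thm}

The answer can also be expressed through classical invariants. The volume ratio of a $k$-dimensional space $Y$ is $\vr(Y)=\min(\vol B_Y/\vol E)^{1/k}$, the minimum being over ellipsoids $E\subseteq B_Y$. Writing $d_{BM}$ for the Banach--Mazur distance, put
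\[V(X)=\sup_{Y\text{ subspace of }X}\sqrt{\dim Y}\cdot\vr(Y),\qquad Q(X)=\sup_{Y\text{ quotient of }X}\frac{\dim Y}{d_{BM}(Y,\ell^\infty_{\dim Y})}.\]

\begin{thm}\label{thm:cube}
For every $d$-dimensional normed space $X$,
\[V(X)\lesssim N(X)\lesssim V(X)\log^3d,\qquad\qquad Q(X)\le N(X)\lesssim Q(X)\log^4d.\]
\end{thm}

The number $Q(X)$ is the lower bound given by the hypercube adversary of \cite{FL} in the best quotient of $X$. Thus the hypercube is essentially the only obstruction to nested chasing. Finally, we disprove the conjecture of \cite{BKLLS}.

\begin{thm}\label{thm:mirror}
Every $d$-dimensional space satisfies $\max(\sqrt d,D(X))\lesssim W(X)\le\sqrt{2dD(X)}$. For every $d$ there is a $d$-dimensional space with
\[N(X)\lesssim\sqrt{d\log d}\qquad\text{and}\qquad\sqrt{dD(X)}\gtrsim d^{3/4}.\]
\end{thm}

The first statement shows that Theorem~\ref{thm:width} implies the bound of \cite{BKLLS}. It also shows that the gap $d^{1/4}$ is the largest possible, up to logarithms.

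We now describe the closest earlier work. Lower bounds for nested chasing in terms of $\sfat$ are due to \cite{MG}, and $\sfat$ was used in \cite{BGMM} to bound the oracle complexity of convex optimization. What is new in Theorem~\ref{thm:horizon} is the upper bound. Bounds on the movement of the Steiner point of the form $O(w(K)\sqrt{\log T})$ go back to \cite{BKLLS}. We use the Gaussian form of that estimate, which appears in \cite{LGD}, and our contribution is to remove the dependence on $T$.

The comparison of $W(X)$ with volumes, by means of $K$-convexity, is due in dual language to Dadush, Nikolov, Talwar and Tomczak-Jaegermann \cite{DNTT}. Section~\ref{sec:lower} gives a direct variant of their argument that produces an adversary. They show that $W(X)$ agrees within a factor $O(\log^{5/2}d)$ with the vector balancing constant $\sup_{n}\sup_{f_1,\dots,f_n\in B_{X^*}}\min_{\pm}\|\sum\pm f_i\|_*$. So Theorem~\ref{thm:width} also says that nested chasing in $X$ and vector balancing in $X^*$ have the same value, up to polylogarithmic factors.

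We have not optimized the powers of the logarithms. The algorithms in Theorem~\ref{thm:width} are explicit once the map $A$ is known. The algorithm in Theorem~\ref{thm:horizon} comes from a minimax argument. We make no claims about running time.

\section{Shattered Trees and Competitive Ratio $S_T\log^5T$}\label{sec:horizon}

In this section we prove Theorem~\ref{thm:horizon}. The lower bound is immediate from the following lemma, which we will use again later.

\begin{lem}\label{lem:tree}
Let $(z_\eps)$ be a tree of depth $n$ in $X$ such that $\dist(K_{\alpha+},K_{\alpha-})\ge2\delta_t$ whenever $\alpha$ has length $t-1$. Then, for uniformly random $\eps$,
\[N_n(X)\cdot\E\|z_\eps\|\ge\sum_{t=1}^n\delta_t.\]
\end{lem}

\begin{proof}
Request $K_{\eps_1\dots\eps_t}$ at time $t$, so that $\OPT=\|z_\eps\|$. Given $\eps_1,\dots,\eps_{t-1}$, the distances from $x_{t-1}$ to the two possible next requests sum to at least $2\delta_t$. So step $t$ costs at least $\delta_t$ in expectation.
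\end{proof}

Here is the plan for the upper bound. By duality we may assume that the requests follow a known tree of scenarios, and that each step is measured by a single known linear functional. By sampling we may assume that this tree has polynomial degree. Then only polynomially many functionals matter along any branch. Their values on an offline path can be described to accuracy $2^{-j}$ by a code of about $2^jS_T$ bits. We follow a randomly perturbed best scenario, whose code at scale $2^{-j}$ changes about $2^jS_T$ times. Each change costs about $2^{-j}$, so each scale contributes about $S_T$.

For the rest of the section and in Appendix~\ref{app:predict}, fix
\[S=S_T(X),\qquad L=\lceil\log_2T\rceil,\qquad m=T^4.\]

\subsection{Following a Perturbed Scenario}

A \emph{predictor} is a deterministic rule that reads functionals $\varphi_1,\dots,\varphi_n\in B_{X^*}$ and outputs numbers $p_1,\dots,p_n$, where $p_i$ depends only on $\varphi_1,\dots,\varphi_i$. Our codes will be predictors. The next two lemmas are proved in Appendix~\ref{app:predict}.

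\begin{lem}\label{lem:moving}
Let $j\ge1$ be an integer with $2^{-j}\ge SL/T$, and let $n\geq1$. There is a family $\mathcal E_j$ of predictors with $\log|\mathcal E_j|\le2^{j+1}SL^2\log(2n+1)$ and the following property. For all $\varphi_1,\dots,\varphi_n\in B_{X^*}$ and every path $0,z_1,\dots,z_n$ in $X$ of length at most $1$, some member of $\mathcal E_j$ satisfies
\[|p_i-\varphi_i(z_i)|\le4\cdot2^{-j}\quad\text{for all }i.\]
\end{lem}

\begin{lem}\label{lem:sample}
If $\varphi_1,\dots,\varphi_m$ are independent samples from a finitely supported distribution on $B_{X^*}$, then $\E\big\|\frac1m\sum_i\varphi_i-\E\varphi_1\big\|_*\lesssim S/T$.
\end{lem}

\begin{defn}
A \emph{scenario tree} is a finite rooted tree with all leaves at depth $T$, in which each leaf $\omega$ carries a path $0=y^\omega_0,y_1^\omega,\dots,y^\omega_T$ in $X$ of length at most $1$. For a node $v$ at depth $t$, let
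\[P_v=\conv\{y^\omega_t:\omega\text{ is a leaf at or below }v\}\subseteq B_X.\]
A \emph{selection} is a choice of $x_v\in P_v$ for every node $v$.
\end{defn}

The following lemma is the core of the proof. It is a multiscale version of following the perturbed leader \cite{KV}.

\begin{lem}\label{lem:leader}
Consider a scenario tree in which every internal node has $m$ children and every node $v$ carries a functional $f_v\in B_{X^*}$. There is a selection such that every branch $v_0,\dots,v_T$ satisfies
\[\sum_{t=1}^Tf_{v_t}(x_{v_t}-x_{v_{t-1}})\lesssim SL^5.\]
\end{lem}

\begin{proof}
If $T<2SL$, any selection works, since each term is at most $2$. Otherwise let $J$ be the largest integer with $2^{-J}\ge SL/T$. Then $1\le J\le L$ and $T2^{-J}\le2SL$.

\textbf{Codes.} Associate to each leaf $\omega$ a sequence of $n=mT$ functionals and points, as follows. For $t=1,\dots,T$, list in a fixed order the functionals on all $m$ children of the depth $t-1$ ancestor of $\omega$, and pair each of them with the point $y^\omega_{t-1}$. For $1\le j\le J$, let $e_j(\omega)\in\mathcal E_j$ be a predictor given by Lemma~\ref{lem:moving} for this sequence. Note that $2^{-j}\log|\mathcal E_j|\lesssim SL^3$.

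Let $\omega,\omega'$ lie below a node $v$ at depth $t-1$, and let $c$ be a child of $v$. Their sequences begin with the same $mt$ functionals, and $f_c$ is among the last $m$ of these. So $e_j(\omega)=e_j(\omega')$ implies $|f_c(y^{\omega'}_{t-1}-y^\omega_{t-1})|\le8\cdot2^{-j}$. For $j=0$ this bound holds trivially. Applying it at the level just before the first one where the codes differ, or at level $J$ if they never differ, gives
\begin{equation}\label{eq:codes}
|f_c(y^{\omega'}_{t-1}-y^\omega_{t-1})|\le8\cdot2^{-J}+16\sum_{j=1}^J2^{-j}\,\mathbf 1\{e_j(\omega)\ne e_j(\omega')\}.
\end{equation}

\textbf{The selection.} Let $Z_{j,e}$, for $1\le j\le J$ and $e\in\mathcal E_j$, be independent exponential variables of mean $1$. The score of a leaf at time $t$ is
\[G_t(\omega)=\sum_{j=1}^J2^{-j}Z_{j,e_j(\omega)}-\sum_{s=1}^t\|y^\omega_s-y^\omega_{s-1}\|.\]
The \emph{leader} of a node $v$ at depth $t$ is the leaf $\omega(v)$ at or below $v$ that maximizes $G_t$, with ties broken in a fixed order. We select $x_v=\E y_t^{\omega(v)}\in P_v$.

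Fix a branch $v_0,\dots,v_T$. Write $\omega_t=\omega(v_t)$, $M_t=G_t(\omega_t)$ and $\Delta_t=M_{t-1}-M_t$. Since $\omega_t$ also lies below $v_{t-1}$,
\begin{equation}\label{eq:drop}
\Delta_t\ge G_{t-1}(\omega_t)-G_t(\omega_t)=\|y_t^{\omega_t}-y_{t-1}^{\omega_t}\|\ge0.
\end{equation}
We have $M_T\ge-1$, and the maximum of $k$ exponential variables has mean at most $1+\log k$. Hence
\begin{equation}\label{eq:budget}
\sum_{t=1}^T\E\Delta_t\le1+\sum_{j=1}^J2^{-j}(1+\log|\mathcal E_j|)\lesssim SL^4.
\end{equation}

\textbf{Stability.} We claim that
\begin{equation}\label{eq:stable}
2^{-j}\,\Prob\big(e_j(\omega_{t-1})\ne e_j(\omega_t)\big)\le\E\Delta_t.
\end{equation}
Fix $e\in\mathcal E_j$ and condition on all variables except $z=Z_{j,e}$. As a function of $z\geq 0$, each $M_t$ is a maximum of affine functions with slopes $0$ and $2^{-j}$. So there is $\tau_t\in[0,\infty]$ such that, for $z\ne\tau_t$, we have $e_j(\omega_t)=e$ exactly when $z>\tau_t$, and $M_t'(z)=2^{-j}\mathbf 1\{z>\tau_t\}$.

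Up to a null set, the event $e_j(\omega_{t-1})=e\ne e_j(\omega_t)$ is the event $\tau_{t-1}<z<\tau_t$. Suppose that $\tau_{t-1}<\tau_t$, since otherwise this event is empty. By \eqref{eq:drop}, $\Delta_t\geq0$ at $z=\tau_{t-1}$. Integrating its derivative gives $\Delta_t\ge2^{-j}(\min(z,\tau_t)-\tau_{t-1})$ for $z>\tau_{t-1}$. The exponential density equals its own tail function, so
\[\Prob(\tau_{t-1}<z<\tau_t)=\int_{\tau_{t-1}}^{\tau_t}\Prob(z>s)\,ds=\E\big(\min(z,\tau_t)-\tau_{t-1}\big)_+\le2^j\,\E\big[\Delta_t\mathbf 1\{e_j(\omega_{t-1})=e\}\big].\]
Removing the conditioning and summing over $e$ proves \eqref{eq:stable}.

\textbf{Movement.} By \eqref{eq:drop}, \eqref{eq:codes} and \eqref{eq:stable},
\[f_{v_t}(x_{v_t}-x_{v_{t-1}})=\E f_{v_t}(y_t^{\omega_t}-y_{t-1}^{\omega_t})+\E f_{v_t}(y_{t-1}^{\omega_t}-y_{t-1}^{\omega_{t-1}})\le(1+16J)\,\E\Delta_t+8\cdot2^{-J}.\]
Sum over $t$ and use \eqref{eq:budget}.
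\end{proof}

\subsection{From Functionals to the Norm}

We now remove the bound on the degree and replace the functionals by the norm.

\begin{lem}\label{lem:selection}
Every scenario tree has a selection such that $\sum_{t=1}^T\|x_{v_t}-x_{v_{t-1}}\|\lesssim SL^5$ on every branch.
\end{lem}

\begin{proof}
Let $\mathrm{Val}$ be the minimum over selections of the largest cost of a branch. The selections form a finite-dimensional compact convex set, on which the cost of each branch is convex. By the minimax theorem there is a distribution $\pi$ on branches such that $\mathrm{Val}=\min_x\E_\pi\sum_t\|x_{v_t}-x_{v_{t-1}}\|$. Write each norm as a maximum over $B_{X^*}$ and apply the minimax theorem again. This gives functionals $f_v\in B_{X^*}$, with $f_v=0$ at the root, such that
\[\mathrm{Val}=\min_x\E_\pi\sum_{t=1}^Tf_{v_t}(x_{v_t}-x_{v_{t-1}}).\]
For an internal node $v$ of positive probability, let $\pi_v$ be the conditional law of the next node and let $\bar f_v=\E_{c\sim\pi_v}f_c$. Put $\bar f_v=0$ at leaves. Collecting the terms that involve each $x_v$, we get
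\[\mathrm{Val}=\E_\pi\sum_{t=0}^Tb_{v_t},\qquad\text{where } b_v=\min_{x\in P_v}(f_v-\bar f_v)(x).\]

Now build a random $m$-ary tree of depth $T$ whose nodes $u$ have labels $[u]$ in the original tree. The root is labeled by the root. The $m$ children of $u$ are labeled by independent samples from $\pi_{[u]}$. Each node inherits the functional of its label, and each leaf inherits the path of its label. Let $\hat f_u$ be the average of the functionals on the children of $u$, with $\hat f_u=0$ at leaves.

For each outcome, Lemma~\ref{lem:leader} gives a selection $(x_u)$ on the new tree, and $x_u\in P_{[u]}\subseteq B_X$. Averaging its guarantee over a uniformly random branch $u_0,\dots,u_T$ gives, for a universal constant $C$,
\[CSL^5\ge\E_u\sum_{t=0}^T(f_{[u_t]}-\hat f_{u_t})(x_{u_t})\ge\E_u\sum_{t=0}^T\Big(b_{[u_t]}-\|\hat f_{u_t}-\bar f_{[u_t]}\|_*\Big).\]
Finally, average over the labels. The labels along any fixed branch have law $\pi$, so the terms $b_{[u_t]}$ contribute $\mathrm{Val}$. By Lemma~\ref{lem:sample}, applied conditionally on $[u_t]$, the other terms contribute $O(S)$ in total.
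\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:horizon}]
Lemma~\ref{lem:tree} gives $S\le N_T(X)$. For the upper bound, call a sequence of at most $T$ requests \emph{admissible} if it has $\OPT\le1$. Prefixes of admissible sequences are admissible. An online algorithm for these sequences assigns to each of them a point of its last request. So the algorithms form a product of compact sets, which is compact.

Each admissible sequence defines a closed condition on algorithms, namely that its cost is at most $CSL^5$, where $C$ is the constant in Lemma~\ref{lem:selection}. We claim that any finitely many of these conditions can be met together. Pad the sequences to length $T$ by repeating the last request, and form their tree of prefixes. Give each leaf an optimal offline path. In this scenario tree, $P_v$ is contained in the last request of the prefix $v$, because that request is convex. So Lemma~\ref{lem:selection} proves the claim.

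By compactness, one algorithm meets all the conditions. Lemma~\ref{lem:reduction} completes the proof.
\end{proof}

\section{Time-independent Chasing with a Soft Steiner Point}\label{sec:soft}

From now on $X$ has dimension $d$, and $W=W(X)$. The minimum defining $W$ is attained, because the constraint is closed and $w(AB_X)\to\infty$ as $A\to\infty$. We say that $X$ is in \emph{optimal position} if it is attained at $A=I$. This can be arranged by a change of coordinates, and it gives
\begin{equation}\label{eq:position}
\|x\|\le|x|,\qquad B_{X^*}\subseteq B_2,\qquad\E\|g\|_*=W\ge\E|g|\gtrsim\sqrt d.
\end{equation}
The nested upper bound comes from a purely Euclidean statement.

\begin{thm}\label{thm:euclid}
Let $K\subset\R^d$ be a convex body containing $0$. There is an online algorithm whose total Euclidean movement is $O(w(K)\sqrt{\log d})$ on every nested sequence of requests contained in $K$, of any length.
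\end{thm}

If a nested sequence in $X$ has $\OPT\le1$, then the sets $K_t\cap B_X$ are nonempty. We can chase them in optimal position using Theorem~\ref{thm:euclid} with $K=B_X$. By \eqref{eq:position} and Lemma~\ref{lem:reduction}, this proves $N(X)\lesssim W\sqrt{\log d}$.

The Steiner point $s(K)=\E\nabla h_K(g)=\E[g\,h_K(g)]\in K$ would prove Theorem~\ref{thm:euclid} if it were updated only polynomially often. A centroid does need only polynomially many updates, because every cut through it removes volume. We average exponentially tilted centroids to get both properties at once.

\begin{defn}
For a convex body $\Omega$ with nonempty interior, let $\Lambda_\Omega(\theta)=\log\int_\Omega e^{\langle\theta,x\rangle}dx$. Let $\mu_{\Omega,\theta}$ be the probability measure on $\Omega$ with density proportional to $e^{\langle\theta,x\rangle}$. Its mean is $\nabla\Lambda_\Omega(\theta)$. For $\beta>0$, the \emph{soft Steiner point} is
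\[s_\beta(\Omega)=\E\,\nabla\Lambda_\Omega(\beta g)=\frac1\beta\,\E\big[g\,\Lambda_\Omega(\beta g)\big].\]
\end{defn}

The two expressions agree by Gaussian integration by parts, and the first shows that $s_\beta(\Omega)\in\Omega$.

\begin{lem}\label{lem:progress}
Let $\Omega'\subseteq\Omega\subseteq3B_2$ be convex bodies with nonempty interior. If $s_\beta(\Omega)\notin\Omega'$, then
\[\E\big[\Lambda_\Omega(\beta g)-\Lambda_{\Omega'}(\beta g)\big]\ge\frac1{12(d+6\beta\sqrt d)}.\]
\end{lem}

\begin{proof}
Choose an affine function $\ell$ that vanishes at $s_\beta(\Omega)$ and is negative on $\Omega'$. Scale it so that $\max_\Omega|\ell|=1$, and let this maximum be attained at $z$. The mixture $\nu=\E\mu_{\Omega,\beta g}$ has mean $s_\beta(\Omega)$, so $\int\ell\,d\nu=0$. Since $\Lambda_\Omega(\theta)-\Lambda_{\Omega'}(\theta)=-\log\mu_{\Omega,\theta}(\Omega')\ge\mu_{\Omega,\theta}(\ell>0)$, the left side of the lemma is at least
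\[\nu(\ell>0)\ge\int\ell_+\,d\nu=\frac12\,\E\int|\ell|\,d\mu_{\Omega,\beta g}.\]

Fix $\theta$ and write $\mu=\mu_{\Omega,\theta}$. Let $\eta=\frac1{2(d+6|\theta|)}$. The map $H(x)=(1-\eta)x+\eta z$ sends $\Omega$ into itself and moves each point by at most $6\eta$. Restricting the integral to $H(\Omega)$ and changing variables,
\[\int|\ell|\,d\mu\ge(1-\eta)^de^{-6\eta|\theta|}\int|\ell\circ H|\,d\mu\ge\frac12\int|\ell\circ H|\,d\mu\ge\frac12\Big(\eta-\int|\ell|\,d\mu\Big).\]
Therefore $\int|\ell|\,d\mu\ge\eta/3=\frac1{6(d+6|\theta|)}$. Take $\theta=\beta g$ and apply Jensen's inequality, using $\E|g|\le\sqrt d$.
\end{proof}

We will also use the standard estimate
\begin{equation}\label{eq:max}
\E\max_{j\le n}\langle v_j,g\rangle^2\lesssim\log(n+1)\qquad\text{for }v_1,\dots,v_n\in B_2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
We may assume that $K\neq\{0\}$ and scale so that $w(K)=1$. For $x\in K$ we have $1\ge\E\langle g,x\rangle_+=|x|/\sqrt{2\pi}$. Set $\beta=d^2$ and $r=d^{-6}$. Then $\Omega_0=K+rB_2$ lies in $3B_2$. (Padding by a small ball is borrowed from \cite{BKLLS}.)

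The algorithm keeps an \emph{anchor} $y_j$, initially $y_0=s_\beta(\Omega_0)$. On receiving $K_t$ it does the following.
\begin{enumerate}
\item If $y_j\notin K_t+rB_2$, set $\Omega_{j+1}=K_t+rB_2$ and $y_{j+1}=s_\beta(\Omega_{j+1})$, and increase $j$ by one.
\item Move to the Steiner point of the nonempty set $C_t=K_t\cap(y_j+rB_2)$.
\end{enumerate}
Fix a request sequence, and let $J$ be the number of times the anchor changes.

\textbf{Number of anchors.} Let $\Delta_j=\Lambda_{\Omega_{j-1}}(\beta g)-\Lambda_{\Omega_j}(\beta g)\ge0$ and $\Gamma=\sum_{j=1}^J\Delta_j$. Since $\Omega_J$ contains a ball of radius $r$,
\[\Gamma=\Lambda_{\Omega_0}(\beta g)-\Lambda_{\Omega_J}(\beta g)\le\beta\big(h_{\Omega_0}(g)+h_{\Omega_0}(-g)\big)+d\log(3/r).\]
The variable $h_{\Omega_0}(g)$ has mean in $[0,2]$. Its variance is at most $9$ by the Gaussian Poincar\'e inequality. Hence $(\E\Gamma^2)^{1/2}\lesssim\beta$. Lemma~\ref{lem:progress} gives $\E\Delta_j\gtrsim d^{-5/2}$ for each $j$, so $J\lesssim d^{9/2}$.

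\textbf{Movement of the anchor.} Let $v_j$ be the unit vector in the direction of $y_{j-1}-y_j$. By Cauchy--Schwarz and \eqref{eq:max},
\[\sum_{j=1}^J|y_{j-1}-y_j|=\frac1\beta\sum_{j=1}^J\E\big[\Delta_j\langle v_j,g\rangle\big]\le\frac1\beta\,\E\Big[\Gamma\max_{j\le J}|\langle v_j,g\rangle|\Big]\lesssim\sqrt{\log(J+1)}\lesssim\sqrt{\log d}.\]

\textbf{Movement around an anchor.} Suppose that the same anchor is used at times $a,\dots,b$. The sets $C_a\supseteq\dots\supseteq C_b$ lie in a ball of radius $r$, so
\[\sum_{t=a+1}^b|s(C_{t-1})-s(C_t)|\le\E\big[|g|\,(h_{C_a}(g)-h_{C_b}(g))\big]\le2r\,\E|g|^2=2rd.\]
The first move costs at most $3$. Any later move at which the anchor changes costs at most $2r$ more than the movement of the anchor. Altogether these terms add at most $3+(J+1)(2d+2)r\lesssim1$.
\end{proof}

\begin{rem}
The factor $\sqrt{\log d}$ in Theorem~\ref{thm:euclid} cannot be improved. The standard simplex has Gaussian width of order $\sqrt{\log d}$, and chasing its faces can cost $\Omega(\log d)$; see \cite{LGD}.
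\end{rem}

\section{Competitive Ratio $W\sqrt{\log T}$ for General Requests}

Here we prove the last bound of Theorem~\ref{thm:width}. The algorithm is Sellke's functional Steiner point \cite{Sel}, with the averaging measure replaced by a truncated Gaussian in optimal position. It does not need to know $T$.

\begin{proof}[Proof that $R_T(X)\lesssim W\sqrt{\log T}$]
Let $\Psi_0=0$ and
\[\Psi_t(\theta)=\min\Big\{\sum_{s=1}^t\|y_s-y_{s-1}\|-\langle\theta,y_t\rangle\ :\ y_0=0,\ y_s\in K_s\text{ for }1\le s\le t\Big\}.\]
This function is concave and Lipschitz. Wherever it is differentiable, $-\nabla\Psi_t(\theta)$ is the endpoint of a minimizing path, so it lies in $K_t$. For $\theta\in B_{X^*}$, the triangle inequality gives
\[0=\Psi_0(\theta)\le\Psi_1(\theta)\le\dots\le\Psi_T(\theta)\le2\,\OPT.\]

Let $\gamma$ be the density of $g/(2W)$, and let $\rho$ be the probability density proportional to $(1-\|\theta\|_*)_+\,\gamma(\theta)$. By \eqref{eq:position}, the normalizing integral is at least $\frac12$. The function $\rho$ is Lipschitz and supported on $B_{X^*}$. For almost every $\theta$ and all $f\in B_{X^*}$,
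\[|\langle f,\nabla\rho(\theta)\rangle|\le2\gamma(\theta)\big(1+4W^2|\langle f,\theta\rangle|\big).\]
We play
\[x_t=-\int\nabla\Psi_t\,\rho\,d\theta=\int\Psi_t\,\nabla\rho\,d\theta,\]
which lies in $K_t$ by the first formula. Choose $f_t\in B_{X^*}\subseteq B_2$ with $\|x_t-x_{t-1}\|=\langle f_t,x_t-x_{t-1}\rangle$. Then
\begin{align*}
\sum_{t=1}^T\|x_t-x_{t-1}\|=\sum_{t=1}^T\int(\Psi_t-\Psi_{t-1})\langle f_t,\nabla\rho\rangle\,d\theta
&\le2\,\OPT\int\max_{t\le T}|\langle f_t,\nabla\rho\rangle|\,d\theta\\
&\le4\,\OPT\Big(1+2W\,\E\max_{t\le T}|\langle f_t,g\rangle|\Big).
\end{align*}
Now apply \eqref{eq:max}.
\end{proof}

\section{A Nearly Matching Lower Bound}\label{sec:lower}

To finish Theorem~\ref{thm:width} we need an adversary. Its requests will be faces of a parallelepiped, which we read off from the first-order conditions for optimal position. As in \cite{DNTT}, the external ingredient is Pisier's $K$-convexity inequality.

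\begin{thm}[{Pisier; see \cite[Chapter 2]{Pis}}]\label{thm:pisier}
Let $X$ be $d$-dimensional and let $\Phi:\R^d\to B_X$ be measurable. If $a_j=\E[g_j\Phi(g)]$, then $\E\|\sum_jg_ja_j\|\le\kappa$, where $\kappa=C\log d$ for a universal constant $C$.
\end{thm}

Put $X$ in optimal position, write $h=\|\cdot\|_*$, and define the matrix
\[U=\E\big[\nabla h(g)\,g^\top\big]=\E\big[h(g)(gg^\top-I)\big].\]
The second formula comes from integration by parts, and shows that $U$ is symmetric. Since $h$ is homogeneous, $\tr U=\E h(g)=W$. Since $\nabla h\in B_X$ almost everywhere, Theorem~\ref{thm:pisier} gives $\E\|Ug\|\le\kappa$.

\begin{lem}\label{lem:first}
Every symmetric matrix $M$ satisfies $\tr(MU)\le W\max_{f\in B_{X^*}}\langle f,Mf\rangle$. In particular, $U$ is positive semidefinite.
\end{lem}

\begin{proof}
Let $a\geq0$ be the maximum on the right. For small $\eta>0$, let $P=(I+\eta M)/(1+\eta a)$ and $A=P^{-1/2}$. Every $f\in B_{X^*}\subseteq B_2$ has $|A^{-1}f|^2=\langle f,Pf\rangle\le1$. Hence $\|x\|\le|Ax|$ for all $x$, which means that $AB_X\supseteq B_2$. Since $A=I+\frac\eta2(aI-M)+O(\eta^2)$, minimality and dominated convergence give
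\[0\le\E h(Ag)-\E h(g)=\frac\eta2\tr\big((aI-M)U\big)+o(\eta).\]
This proves the inequality. Taking $M=-vv^\top$, for which $a=0$, gives $\langle v,Uv\rangle\ge0$.
\end{proof}

\begin{lem}\label{lem:triangular}
For some $n\le d$ there are $u_1,\dots,u_n\in X$ and $f_1,\dots,f_n\in B_{X^*}$ such that:
\begin{enumerate}
\item $\langle f_t,u_s\rangle=0$ for $s>t$.
\item The numbers $\sigma_t=\langle f_t,u_t\rangle$ are positive and nonincreasing, and $\sum_t\sigma_t\gtrsim W/\sqrt{\log d}$.
\item $\E\|\sum_{t\le k}g_tu_t\|\le\kappa$ for every $k\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
For $t=1,\dots,d$, let $\Pi_t$ be the orthogonal projection onto $\{Uf_1,\dots,Uf_{t-1}\}^\perp$. Choose $f_t\in B_{X^*}$ to maximize $\sigma_t=|\Pi_tUf_t|$. These numbers are nonincreasing. Let $n$ be the number of positive ones, and for $t\le n$ put $e_t=\Pi_tUf_t/\sigma_t$ and $u_t=Ue_t$.

The $e_t$ are the Gram--Schmidt orthonormalization of the $Uf_t$. So $\langle f_t,u_s\rangle=\langle Uf_t,e_s\rangle$ equals $0$ for $s>t$ and $\sigma_t$ for $s=t$. Property 3 follows from $\E\|Ug\|\le\kappa$ by Jensen's inequality.

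It remains to bound $\sum_t\sigma_t$. Let $\lambda_1\ge\dots\ge\lambda_d\ge0$ be the eigenvalues of $U$, and put $\lambda_j=0$ for $j>d$. Apply Lemma~\ref{lem:first} to $M=U\Pi_tU$. The kernel of $\Pi_t$ has dimension at most $t-1$, so
\[W\sigma_t^2\ge\tr(\Pi_tU^3)\ge\sum_{j\ge t}\lambda_j^3\ge t\lambda_{2t-1}^3.\]
By H\"older's inequality,
\[\frac W2\le\sum_{t=1}^d\lambda_{2t-1}\le W^{1/3}\sum_{t=1}^d\sigma_t^{2/3}t^{-1/3}\le W^{1/3}\Big(\sum_t\sigma_t\Big)^{2/3}(1+\log d)^{1/3}.\]
Rearranging finishes the proof.
\end{proof}

\begin{proof}[Proof that $N_d(X)\gtrsim W/\log^{3/2}d$]
Consider the tree $z_\eps=\sum_{t\le n}\eps_tu_t$. If $\alpha$ has length $t-1$, then $f_t$ is constant on each of $K_{\alpha+}$ and $K_{\alpha-}$, and the two values differ by $2\sigma_t$. By Jensen's inequality, $\E\|z_\eps\|\le\sqrt{\pi/2}\;\E\|\sum_tg_tu_t\|\lesssim\log d$. Now apply Lemma~\ref{lem:tree} with $\delta_t=\sigma_t$.
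\end{proof}

This completes the proof of Theorem~\ref{thm:width}. We deduce Theorem~\ref{thm:cube} in Appendix~\ref{app:cube}.

\section{The Mirror Map Bound Is Not Tight}

A small cube in $X$ is enough to make $D(X)$ large, and the bound $\sqrt{dD(X)}$ then charges all $d$ dimensions for it. Gaussian width, in contrast, is additive over products.

\begin{proof}[Proof of Theorem~\ref{thm:mirror}]
\textbf{The counterexample.} Let $k=\lfloor\sqrt d\rfloor$, and give $\R^k\times\R^{d-k}$ the norm
\[\|(u,y)\|=\max(\|u\|_\infty,|y|).\]
Its unit ball contains $B_2$ and has Gaussian width at most $k+\sqrt d\le2\sqrt d$. So $N(X)\lesssim\sqrt{d\log d}$ by Theorem~\ref{thm:width}. On the other hand, a $1$-strongly convex $\phi$ satisfies $\max_\pm\phi(x\pm e_i)\ge\phi(x)+\frac12$ for each coordinate vector $e_i$. Starting from $0$ and using $e_1,\dots,e_k$ in turn keeps us inside $B_X$. Hence $D(X)\ge k/2$.

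For the general inequalities, we use the fact that the Fenchel conjugate of an $a$-strongly convex function is $\frac1a$-smooth in the dual norm, and conversely.

\textbf{Upper bound on $W$.} Let $\phi$ be $1$-strongly convex with $0\le\phi\le D$ on $B_X$. The function $\psi(\theta)=\max_{x\in B_X}(\langle\theta,x\rangle-\phi(x))$ is $1$-smooth, with $\psi(0)\le0$ and $\psi(\theta)\ge\|\theta\|_*-D$. Choose coordinates in which $B_2$ is the ellipsoid of largest volume in $B_X$. John's theorem gives $I=\sum_ic_if_if_i^\top$ with $\|f_i\|_*=1$, $c_i\ge0$ and $\sum_ic_i=d$. So $g$ has the law of $\sum_i\sqrt{c_i}\,g_if_i$. Adding these independent terms one at a time gives $\E\psi(\eta g)\le\eta^2d/2$ for all $\eta>0$. Thus $W\le\E\|g\|_*\le D/\eta+\eta d/2$, and the best $\eta$ gives $W\le\sqrt{2dD}$.

\textbf{Lower bound on $W$.} We saw in \eqref{eq:position} that $W\gtrsim\sqrt d$. Put $X$ in optimal position. By Sudakov's inequality \cite[Chapter 5]{Pis}, $B_X$ is covered by $\exp(O(W^2/s^2))$ Euclidean balls of radius $s$ with centers in $B_X$. Take $s=\sqrt W$ and call the centers $z_1,\dots,z_n$, so that $\log n\lesssim W$. Let
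\[\psi(\theta)=\log\sum_{i=1}^ne^{\langle\theta,z_i\rangle}+\frac{|\theta|^2}2.\]
Its second derivative in direction $f$ is at most $\|f\|_*^2+|f|^2\le2\|f\|_*^2$. So its conjugate $\psi^*$ is $\frac12$-strongly convex. For $x\in B_X$,
\[-\log n\le\psi^*(x)\le\min_i\frac{|x-z_i|^2}2\le\frac W2.\]
The function $2(\psi^*+\log n)$ therefore shows that $D(X)\lesssim W$.
\end{proof}

\appendix

\section{Predictors and the Proofs of Lemmas~\ref{lem:moving} and~\ref{lem:sample}}\label{app:predict}

If $\delta>S/T$, then $\min(T,\sfat_\delta(B_X))\le S/\delta<T$. Therefore
\begin{equation}\label{eq:sfat}
\sfat_\delta(B_X)\le S/\delta\qquad\text{for all }\delta>S/T.
\end{equation}

\subsection{Predicting a Fixed Point}

The next lemma is a standard construction from online learning \cite{BPS,RST}. We include the proof.

\begin{lem}\label{lem:static}
Suppose that $k=\sfat_\delta(B_X)$ is finite. There is a family of at most $(2n+1)^k$ predictors, with outputs in $[-1,1]$, that has the following property. For all $\varphi_1,\dots,\varphi_n\in B_{X^*}$ and all $z\in B_X$, some member satisfies $|p_i-\varphi_i(z)|\le3\delta$ for all $i$.
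\end{lem}

\begin{proof}
For nonempty $A\subseteq B_X$ and $\varphi\in B_{X^*}$, define
\[p=p(A,\varphi)=\sup\big\{a:\sfat_\delta(A\cap\{\varphi\ge a\})=\sfat_\delta(A)\big\}\in[-1,1].\]
We claim that $A^+=A\cap\{\varphi\ge p+3\delta\}$ and $A^-=A\cap\{\varphi\le p-3\delta\}$ both have smaller $\sfat_\delta$ than $A$. For $A^+$ this holds by definition. Also by definition, $A\cap\{\varphi\ge p-\delta\}$ contains a $\delta$-shattered tree of depth $\sfat_\delta(A)$. If $A^-$ contained one too, joining the two would give a deeper $\delta$-shattered tree in $A$. This proves the claim.

A predictor in the family is specified by a list of at most $k$ \emph{corrections}, each of which is an index in $\{1,\dots,n\}$ together with a sign. It starts with $A=B_X$. On reading $\varphi_i$, it goes through the corrections with index $i$ in order. For each one it replaces $A$ by $A^+$ or $A^-$, according to the sign, computed from the current $A$ and $\varphi_i$. It then outputs $p(A,\varphi_i)$, or $0$ if $A$ is empty.

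Given $z$, form a list by making the appropriate correction for as long as $|p(A,\varphi_i)-\varphi_i(z)|>3\delta$. Each correction keeps $z$ in $A$ and lowers $\sfat_\delta(A)$, so there are at most $k$ of them in total.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
By symmetrization, the expectation is at most $\frac2m\E\sup_{z\in B_X}\sum_i\eps_i\varphi_i(z)$, where the $\eps_i$ are independent signs. Condition on the $\varphi_i$ and take $\delta=2S/T$. By \eqref{eq:sfat} and Lemma~\ref{lem:static}, there are at most $(2m+1)^{T/2}$ vectors in $[-1,1]^m$ such that each $(\varphi_i(z))_{i\le m}$ is within $3\delta$ of one of them in every coordinate. The maximal inequality for finitely many subgaussian variables now gives the bound
\[6\delta+2\sqrt{\frac{T\log(2m+1)}m}\lesssim\frac ST,\]
since $m=T^4$ and $S\ge1$.
\end{proof}

\subsection{Predicting a Moving Point}

A path of length $1$ can be built from $2^l$ increments of size $2^{-l}$ at each level $l$. By \eqref{eq:sfat}, the code length needed for an increment is proportional to its size. So each level costs about as much as a single fixed point.

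\begin{proof}[Proof of Lemma~\ref{lem:moving}]
Write $z_i=\zeta(s_i)$, where $\zeta:[0,1]\to X$ is $1$-Lipschitz, $\zeta(0)=0$, and $s_1\le\dots\le s_n$. Partition $[0,1]$ into $2^l$ dyadic intervals of level $l$, all half-open except the last. Let $I_l(s)$ be the one containing $s$. For an interval $I$ of level $l\ge1$ with left endpoint $a$, whose parent has left endpoint $a'$, let $u_I=2^l(\zeta(a)-\zeta(a'))\in B_X$. By telescoping,
\[\Big\|z_i-\sum_{l=1}^j2^{-l}u_{I_l(s_i)}\Big\|\le2^{-j}.\]

The hypothesis on $j$ implies $j\le L$. It also implies that $\delta_l=2^{l-j}/L$ is at least $2S/T$ for $l\geq1$. A member of $\mathcal E_j$ is specified by two pieces of data:
\begin{enumerate}
\item a nondecreasing sequence of $n$ intervals of level $j$;
\item for each interval $I$ of each level $l\in\{1,\dots,j\}$, a predictor $p^I$ from Lemma~\ref{lem:static} with $\delta=\delta_l$.
\end{enumerate}
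It runs every $p^I$ on the whole sequence of functionals. At step $i$ it outputs $\sum_{l=1}^j2^{-l}p_i^{I_l}$, where $I_l$ is the level $l$ interval containing the $i$th interval of its sequence.

Choose the sequence to be $(I_j(s_i))_{i\le n}$, and choose each $p^I$ to be accurate for the point $u_I$. The error at each step is then at most
\[2^{-j}+\sum_{l=1}^j2^{-l}\cdot3\delta_l\le4\cdot2^{-j}.\]
There are at most $(n+1)^{2^j}$ nondecreasing sequences. So by \eqref{eq:sfat},
\[\log|\mathcal E_j|\le\Big(2^j+\sum_{l=1}^j2^l\cdot\frac S{\delta_l}\Big)\log(2n+1)=2^j(1+jSL)\log(2n+1)\le2^{j+1}SL^2\log(2n+1).\qedhere\]
\end{proof}

\section{Volume Ratios, Cubes, and the Proof of Theorem~\ref{thm:cube}}\label{app:cube}

Call $F=(f_1,\dots,f_k):X\to\R^k$ a \emph{contraction} if every $f_t$ lies in $B_{X^*}$. Then $Q(X)$ is the supremum of $k\gamma$ over contractions with $FB_X\supseteq[-\gamma,\gamma]^k$. Recall that the Euclidean unit ball of $\R^k$ has volume between $(c/\sqrt k)^k$ and $(5/\sqrt k)^k$, where $c>0$ is a universal constant.

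\subsection{Lower Bounds}

If $FB_X\supseteq[-\gamma,\gamma]^k$, choose $z_\eps\in B_X$ with $Fz_\eps=\gamma\eps$. This tree is $\gamma$-shattered, so $N(X)\ge Q(X)$ by Lemma~\ref{lem:tree}. The next lemma shows that volume can take the place of the cube.

\begin{lem}\label{lem:volume}
Every contraction $F:X\to\R^k$ satisfies $N(X)\ge\frac k{2e}\vol(FB_X)^{1/k}$.
\end{lem}

\begin{proof}
Let $c=\frac1{2e}$, and let $P\subset\R^k$ be a convex body of volume $v^k>0$. Suppose that an adversary reveals the coordinates $b_1,\dots,b_k$ of a point of $P$, choosing each $b_t$ after hearing a guess $a_t$. We claim that it can force $\sum_t|b_t-a_t|\ge ckv$.

This is clear for $k=1$. For $k>1$, let $P_b$ be the section of $P$ with first coordinate $b$. By induction, it suffices to find a nonempty section with
\[|b-a_1|+c(k-1)\vol(P_b)^{1/(k-1)}\ge ckv.\]
If there were none, we would get the contradiction
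\[v^k\le\int_\R\Big(\frac{(ckv-|b-a_1|)_+}{c(k-1)}\Big)^{k-1}db=2c\Big(\frac k{k-1}\Big)^{k-1}v^k<v^k.\]

Now take $P=FB_X$ and $a_t=f_t(x_{t-1})$, and request $K_t=\{x\in B_X:f_s(x)=b_s\text{ for }s\le t\}$. Step $t$ costs at least $|b_t-a_t|$, while $\OPT\le1$.
\end{proof}

Let $Y$ be a $k$-dimensional subspace of $X$, with coordinates in which the Euclidean ball is the ellipsoid of largest volume in $B_Y$. John's theorem gives $I=\sum_ic_i\varphi_i\varphi_i^\top$ with $\varphi_i\in B_{Y^*}$, $c_i\geq0$ and $\sum_ic_i=k$. So for every orthogonal projection $\Pi$, some $\varphi_i$ has $|\Pi\varphi_i|^2\ge\tr(\Pi)/k$. Choosing greedily, as in the Dvoretzky--Rogers lemma, we obtain $f_1,\dots,f_k\in B_{Y^*}$ with $|\det(f_1,\dots,f_k)|\ge\sqrt{k!/k^k}\ge e^{-k/2}$.

By Hahn--Banach, these functionals extend to a contraction $F$ on $X$. It satisfies
\[\vol(FB_X)^{1/k}\ge\vol(FB_Y)^{1/k}\gtrsim\vr(Y)/\sqrt k.\]
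Lemma~\ref{lem:volume} now gives $N(X)\gtrsim V(X)$.

\subsection{Upper Bounds}

Since $N(X)\lesssim W\sqrt{\log d}$, it suffices to show that $V(X)\gtrsim W/\log^{5/2}d$ and $Q(X)\gtrsim W/\log^{7/2}d$.

Take $u_t,f_t,\sigma_t$ from Lemma~\ref{lem:triangular}, and choose $k$ to maximize $k\sigma_k$. Then $\sum_t\sigma_t\le k\sigma_k(1+\log d)$, so $k\sigma_k\gtrsim W/\log^{3/2}d$. Let $Y$ be the span of $u_1,\dots,u_k$, and let $F=(f_1,\dots,f_k)$. In the basis $(u_t)$, the restriction of $F$ to $Y$ is triangular, with diagonal entries at least $\sigma_k$. Put $P=FB_Y\subseteq[-1,1]^k$ and $v=\vol(P)^{1/k}$.

The Gaussian vector $F(\sum_{t\le k}g_tu_t)$ has density at most $(\sqrt{2\pi}\,\sigma_k)^{-k}$. By Markov's inequality, it lies in $2\kappa P$ with probability at least $\frac12$. Therefore $v\gtrsim\sigma_k/\kappa$, and
\begin{equation}\label{eq:kv}
kv\gtrsim W/\log^{5/2}d.
\end{equation}
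By Hadamard's inequality, an ellipsoid contained in $[-1,1]^k$ has at most the volume of the Euclidean unit ball. So $\vr(Y)\gtrsim\sqrt k\,v$, and $V(X)\gtrsim kv$ as required.

To find a cube we use the following theorem.

\begin{thm}[{Mendelson and Vershynin \cite[Theorem 1]{MV}}]
There are universal constants $c,C>0$ for which the following holds. Let $P\subseteq[-1,1]^k$ and $0<s<1$. Let $q$ be the largest size of a set $I$ of coordinates admitting levels $(a_i)_{i\in I}$ such that, for every $\eps\in\{\pm1\}^I$, some $p^\eps\in P$ has $\eps_i(p^\eps_i-a_i)\ge cs$ for all $i\in I$. Then $P$ is covered by $(2/s)^{Cq}$ Euclidean balls of radius $s\sqrt k$.
\end{thm}

Apply this with $s=v/10$. Comparing volumes shows that at least $2^k$ balls are needed. By \eqref{eq:kv} and $W\gtrsim\sqrt d$ we have $v\gtrsim1/d$, so $q\gtrsim k/\log d$.

Since $P$ is convex and symmetric, it contains the points $z^\eps=(p^\eps-p^{-\eps})/2$. They satisfy $\eps_iz^\eps_i\ge cs$ for all $i\in I$. So the projection of $P$ onto the coordinates in $I$ has support function at least $cs\|\cdot\|_1$, and hence contains $[-cs,cs]^I$. The contraction $(f_i)_{i\in I}$ therefore shows that
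\[Q(X)\ge qcs\gtrsim\frac{kv}{\log d}\gtrsim\frac W{\log^{7/2}d}.\]
This completes the proof of Theorem~\ref{thm:cube}.\qed

\end{document}
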